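# Equidistribution of thin group orbits along norm balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a Zariski dense discrete subgroup of a simple Lie group $G$ of real rank one, with finite Bowen–Margulis–Sullivan measure. Every Zariski dense geometrically finite group is an example. Let $X$ be a lattice quotient $G/\Lambda$, or a torus on which $\Gamma$ acts through an irreducible representation of $G$. We prove that for every $x\in X$ with infinite orbit and every $\varphi\in C_c(X)$,
$$\lim_{T\to\infty}\frac1{\#\Gamma_T}\sum_{\gamma\in\Gamma_T}\varphi(\gamma x)=\int_X\varphi\,dm_X,$$
where $\Gamma_T$ is the ball of radius $T$ and $m_X$ is the Haar measure. There is no average over $T$ and no condition on the critical exponent. By duality we obtain the limiting distribution of lattice orbits on the infinite volume space $\Gamma\backslash G$. We also show that the curvatures of a bounded Apollonian packing are either all rational or uniformly distributed modulo one.

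## 1 Introduction

### 1.1 The problem and the main results

This paper is about the distribution of individual orbits of a discrete group of infinite covolume, when the group elements are ordered by size.

Let $G$ be a connected simple Lie group of real rank one with finite centre. Let $\mathbf H=G/K$ be its symmetric space, scaled to have curvature at most $-1$. Put $o=eK$, $|g|=d(o,go)$ and $\overline{\mathbf H}=\mathbf H\cup\partial\mathbf H$. Let $\Gamma<G$ be a Zariski dense discrete subgroup with critical exponent $\delta$, and put
$$\Gamma_T=\{\gamma\in\Gamma:|\gamma|\le T\}.$$
For $G=\mathrm{SO}(d,1)^\circ$ these are the Hilbert–Schmidt norm balls.

**We assume throughout that the Bowen–Margulis–Sullivan (BMS) measure of $\Gamma$ is finite.** This holds for all geometrically finite groups [Su, CI], and it is equivalent to $\#\Gamma_T\asymp e^{\delta T}$ [Ro].

Let $(\nu_p)_{p\in\mathbf H}$ be the Patterson–Sullivan density, and write $\mathsf D_z$ for a Dirac mass. The length spectrum of $\Gamma$ is non-arithmetic [Ki]. So Roblin's theorem [Ro, Theorem 4.1.1] gives $\kappa>0$ such that, for all $p,q\in\mathbf H$,
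$$e^{-\delta T}\sum_{d(p,\gamma q)\le T}\mathsf D_{\gamma q}\otimes\mathsf D_{\gamma^{-1}p}\longrightarrow\kappa\,\nu_p\otimes\nu_q\quad\text{on }\overline{\mathbf H}\times\overline{\mathbf H}.\tag{1.1}$$

We let $\Gamma$ act on a space $X$ of one of two kinds.

- **(a)** $X=G/\Lambda$, where $\Lambda$ is any lattice in $G$. Here $V=\mathfrak g$ is the adjoint representation.
- **(b)** $X=\mathbb R^n/\mathbb Z^n$, where $V=\mathbb R^n$ is a nontrivial irreducible representation of $G$ in which $\Gamma$ preserves $\mathbb Z^n$. Here $\exp(v)x$ means $x+v$.

In both cases $\gamma\exp(v)x=\exp(\gamma v)\gamma x$. Let $m_X$ be the Haar probability measure. Let $m_x$ be the uniform probability measure on $\Gamma x$ if this orbit is finite, and let $m_x=m_X$ otherwise.

**Theorem 1.1.** *For every $x\in X$ and all $p,q\in\mathbf H$,*
$$e^{-\delta T}\sum_{d(p,\gamma q)\le T}\mathsf D_{\gamma q}\otimes\mathsf D_{\gamma^{-1}p}\otimes\mathsf D_{\gamma x}\longrightarrow\kappa\,\nu_p\otimes\nu_q\otimes m_x\qquad(T\to\infty).$$
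*In particular, $\frac1{\#\Gamma_T}\sum_{\gamma\in\Gamma_T}\mathsf D_{\gamma x}\to m_x$.*

In case (a) the two groups can exchange roles.

**Corollary 1.2.** *Let $\Lambda<G$ be a lattice. Let $g_0\in G$ be such that $\Gamma\cap g_0\Lambda g_0^{-1}$ has infinite index in $\Gamma$. Then for every $\varphi\in C_c(\Gamma\backslash G)$,*
$$\lim_{T\to\infty}e^{-\delta T}\sum_{\alpha\in\Lambda,\ |\alpha|\le T}\varphi(\Gamma g_0\alpha)=\frac{\kappa\,\|\nu_{g_0o}\|}{\operatorname{vol}(G/\Lambda)}\int_{\Gamma\backslash G}\varphi(\Gamma g)\,\|\nu_{go}\|\,dg.$$

The limit depends on the starting point, and its density is the Patterson–Sullivan eigenfunction $g\mapsto\|\nu_{go}\|$. The excluded points $\Gamma g_0$ have discrete $\Lambda$-orbits.

Case (b) has the following application.

**Corollary 1.3.** *Suppose that a bounded Apollonian circle packing contains a circle of irrational curvature. Then the curvatures of its circles, ordered by size and counted with multiplicity, are uniformly distributed modulo one.*

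For example, this applies to the numbers $\alpha\cdot\operatorname{curv}(C)$, where $\alpha$ is irrational and $C$ runs over a bounded integral packing.

### 1.2 Earlier work and the duality principle

The duality principle of Gorodnik and Weiss [GW] reduces the distribution of lattice orbits on $H\backslash G$ to two facts about skewed balls in $H$: their growth, and their equidistribution in $G/\Lambda$. For discrete $H$ this was carried out when $H$ is itself a lattice [Oh, GW].

Bersudsky and Xing [BX] applied the principle to a stabiliser with infinitely many connected components, and found a non-invariant limiting density. They estimate the skewed balls, prove that the limiting measure has unipotent invariance, and conclude with Ratner's theorem and linearisation. See [BS] for a later development.

We follow that plan for $H=\Gamma$, where every component is a point. Two features of [BX] are then lost. The sum over components diverges, so no finite set of components carries the mass. Also, $H$ has no connected unipotent subgroup to supply the invariance.

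For groups of infinite covolume, the results we know of that hold for every starting point concern other averages.

- Benoist and Quint [BQ1, BQ2] proved that orbits are finite or dense, and that random walks equidistribute in Cesàro average. For tori see also [BFLM]. The Cesàro average has since been removed in several settings [Be, BH].
- Gekhtman, Taylor and Tiozzo [GTT] treated word spheres in hyperbolic groups, with an additional average over the radius. This is the closest earlier result on counting measures.
- Expanding translates of self-similar measures, and of their smooth images, were treated in [BHZ, Sh].

We know of no earlier theorem of this kind for metric balls in a thin group, even a Schottky group. Our proof does not use the results in this list, but it borrows ideas. The heights of Section 3 are Margulis functions [EM], applied to finite orbits and to the diagonal as in [BQ1]. Section 4 is a drift argument in the tradition of [Ra] and [BQ1]. Its closest relatives in infinite volume are the joining theorems of Mohammadi–Oh [MO] and Warren [Wa]. The new ingredients are a dimension estimate for the limiting measure (Proposition 3.5), and a covering argument that uses it to select the scale of the drift.

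### 1.3 An equidistribution theorem on the space of horospheres

Fix an Iwasawa decomposition $G=KAU$, and let $M$ be the centraliser of $A$ in $K$. Write $A=\{a_t\}$, so that $a_to$ is a unit speed geodesic tending to the point $\xi_0$ fixed by $MAU$. We identify
$$\Omega:=G/U\cong K\times\mathbb R,\qquad ka_sU\leftrightarrow(k,s).$$
We call $s$ the *level* of this point and $\xi=k\xi_0$ its *direction*. The space of horospheres is $\Omega/M=\partial\mathbf H\times\mathbb R$.

Put $\nu=\nu_o$. The Burger–Roblin measure
$$dm=e^{\delta s}\,d\nu\,ds$$
on $\Omega/M$ is $\Gamma$-invariant. We use the same letters for the right $M$-invariant lifts of $\nu$ and $m$ to $K$ and $\Omega$.

Fix $q\in\mathbf H$ and a positive function $u\in C(\overline{\mathbf H})$ with $\kappa\delta\,\nu_q(u)=1$. On $\overline{\mathbf H}\times\mathbb R\times X$ define
$$\eta_T=e^{-\delta T}\sum_{\gamma\in\Gamma}u(\gamma^{-1}o)\,\mathsf D_{(\gamma q,\ d(o,\gamma q)-T,\ \gamma x)}.$$

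**Theorem 1.4.** *If $\Gamma x$ is infinite, then $\eta_T\to m\otimes m_X$ vaguely as $T\to\infty$.*

### 1.4 Structure of the paper and further questions

- Section 2 contains the counting estimates. One of them is proved in Appendix A.
- Section 3 shows that a limit of the $\eta_T$ loses no mass and has positive dimension in the fibres. Section 4 derives unipotent invariance, and Section 5 proves Theorem 1.4.
- Section 6 deduces Theorem 1.1 and the corollaries.

We obtain no rate of convergence. We do not treat higher rank, infinite BMS measure, or quotients of Lie groups larger than $G$.

The letter $C$ denotes constants that may depend on the data fixed so far, but not on the running parameters $T,t,n,N$.

## 2 Estimates on balls in $\Gamma$

### 2.1 Shadows and thick times

Let $\xi(t)$ be the unit speed ray from $o$ to $\xi$. The shadow $O_D(g)$ is the set of $\xi$ whose ray passes within distance $D$ of $go$. We use three standard facts.

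- The measure $\nu$ has no atoms [Ro].
- There is $D_0$ such that $\nu(O_D(\gamma))\asymp_De^{-\delta|\gamma|}$ for $D\ge D_0$ and $\gamma\in\Gamma$. This is the shadow lemma [Ro].
- The geodesic flow is mixing for the BMS measure [Ba].

Call $t\ge0$ *$D$-thick* for $\xi$ if $d(\xi(t),\Gamma o)\le D$.

**Lemma 2.1.** *For every $\theta>0$ there is $D\ge2D_0$ with the following property. For every $\ell>0$ and $\nu$-almost every $\xi$, the set of $j\in\mathbb N$ for which $j\ell$ is not $D$-thick has upper density less than $\theta$.*

*Proof.* Choose $D$ so that the vectors based within $D-2$ of $\Gamma o$ carry more than a fraction $1-\theta$ of the BMS measure. The time-$\ell$ map is ergodic, so Birkhoff's theorem applies to this set.

In Hopf coordinates the BMS measure is equivalent to $\nu\otimes\nu\otimes\mathrm{Leb}$. Hence for almost every $\xi$ there is a Birkhoff generic vector pointing to $\xi$, whose horosphere centred at $\xi$ passes within distance $1$ of $o$. At all large times $t$, its geodesic is within distance $2$ of $\xi(t)$. ∎

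If $t$ is $D$-thick for $\xi$, choose measurably $f_t=f_t(\xi)\in\Gamma$ with $d(\xi(t),f_to)\le D$. For $\omega=(k,s)\in\Omega$ with direction $\xi$, the action on levels is
$$s(g^{-1}\omega)=s-\lim_{z\to\xi}\big(d(o,z)-d(go,z)\big).\tag{2.1}$$
Consequently
$$f_t=ka_tg\ \text{ with }|g|\le D,\qquad|s(f_t^{-1}\omega)-(s-t)|\le D.\tag{2.2}$$

Let $Y$ be a $\Gamma$-space, and let $\eta$ be a $\Gamma$-invariant measure on $\Omega\times Y$ whose projection to $\Omega$ is at most $m$. Let $W_R$ be the set of points with $|s|\le R$. Let $\Theta_t$ be the set of points for whose direction $t$ is $D$-thick. Splitting according to the value of $f_t$ and using invariance, we get for every $\Phi\ge0$
$$\int_{W_R\cap\Theta_t}\Phi(f_t,f_t^{-1}y)\,d\eta(y)\le\sum_{f\in\Gamma_{t+D}}\int_{\{s\le R+D-t\}}\Phi(f,y)\,d\eta(y).\tag{2.3}$$
If $D$ is given by Lemma 2.1 for $\theta=1/2$, then Fatou's lemma gives, for every Borel set $Z$,
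$$\eta(Z\cap W_R)\le2\limsup_{t\to\infty}\eta(Z\cap W_R\cap\Theta_t).\tag{2.4}$$

**Lemma 2.2.** *Let $Y$ be countable and let $\eta$ be as above. Then $\eta(\Omega\times\{z\})=0$ for every $z\in Y$ with infinite orbit.*

*Proof.* Apply (2.3) with $\Phi(f,(\omega,z'))=\mathbf 1[fz'=z]$. Since $m\{s\le R+D-t\}\le Ce^{-\delta t}$,
$$\eta\big((\Omega\times\{z\})\cap W_R\cap\Theta_t\big)\le Ce^{-\delta t}\max_{z'}\#\{f\in\Gamma_{t+D}:fz'=z\}.$$
The set $\{f\in\Gamma:fz'=z\}$ is empty or a coset of the stabiliser of $z$, which has infinite index. By Lemma A.1 the right side tends to $0$. Now use (2.4). ∎

### 2.2 Expansion of vectors

We give each representation of $G$ a $K$-invariant inner product for which the $a_t$ are symmetric. In this subsection $V$ is any nontrivial irreducible real representation.

Let $e^{\lambda t}$ be the largest eigenvalue of $a_t$ for $t>0$, and let $V^+$ be its eigenspace. Then $\lambda>0$, the group $U$ fixes $V^+$ pointwise, and $g$ has operator norm $e^{\lambda|g|}$. Let $V'$ be the sum of all the eigenspaces except the lowest one. It is $MAU$-invariant, so $V'_\zeta:=gV'$ depends only on $\zeta=g\xi_0$.

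**Lemma 2.3.**

1. *For $v\ne0$ we have $\nu\{\zeta:v\in V'_\zeta\}=0$.*
2. *For every $\varepsilon>0$ there is $c>0$ such that, for all large $T$ and all $v\in V$,*
$$\#\{h\in\Gamma_T:|hv|<ce^{\lambda T}|v|\}\le\varepsilon e^{\delta T}.$$

*Proof.* (1) For a subspace $E$ put $Z_E=\{\zeta:E\subset V'_\zeta\}$. Suppose (1) fails. Let $\mathcal E$ be the set of subspaces of maximal dimension among those with $\nu(Z_E)>0$.

Distinct members $E,E'$ of $\mathcal E$ satisfy $\nu(Z_E\cap Z_{E'})=\nu(Z_{E+E'})=0$. So $\mathcal E$ is a countable $\Gamma$-set. Lemma 2.2, applied to $\sum_{E}m|_{\{\xi\in Z_E\}}\otimes\mathsf D_E$, shows that each $E\in\mathcal E$ is invariant under a subgroup of finite index. By Zariski density $E$ is $G$-invariant, so $E=V$. This is absurd, because $V'\ne V$.

(2) Put $F(\zeta,v)=\operatorname{dist}(v,V'_\zeta)$. Let $\zeta$ be the endpoint of the ray from $o$ through $h^{-1}o$. Writing $h=k_1a_{|h|}k_2$, we see that $F(\zeta,v)$ is the norm of the $V^+$-component of $k_2v$. Hence $|hv|\ge e^{\lambda|h|}F(\zeta,v)$.

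By (1) and compactness, $\nu\{F(\cdot,v)\le c'\}\to0$ as $c'\to0$, uniformly over unit vectors $v$. By (1.1), the points $\zeta$ for $h\in\Gamma_T$ equidistribute towards a multiple of $\nu$. This convergence is uniform on equicontinuous families of test functions. Finally, only $O(e^{\delta(T-R)})$ elements have $|h|\le T-R$. Take $R$ large and $c'$ small, and put $c=c'e^{-\lambda R}$. ∎

## 3 Non-escape of mass and non-concentration of the limiting measure

From now on $V,V^+,\lambda$ refer to the representation in (a) or (b). Until Section 6, $x$ has an infinite orbit.

### 3.1 Heights

A *height* on a $\Gamma$-set $Y$ is a function $L:Y\to[0,\infty]$ for which there are constants $0<b_0\le b_1$ with the following properties.

- **(H1)** $L(hy)\le L(y)+b_1|h|$ for all $h\in\Gamma$ and $y\in Y$.
- **(H2)** For every $\varepsilon>0$ and every sufficiently large $\ell$, there is $L_0>0$ such that
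$$\#\{h\in\Gamma_\ell:L(hy)>L(y)-b_0\ell\}\le\varepsilon e^{\delta\ell}\quad\text{whenever }L_0\le L(y)<\infty.$$

**Lemma 3.1.**

1. *There is a finite, continuous, proper height $L_\infty$ on $X$. There are $B\ge1$ and $c_0>0$ such that, for each $y\in X$, the map $v\mapsto\exp(v)y$ is injective on $\{|v|\le c_0e^{-BL_\infty(y)}\}$.*
2. *For each finite orbit $F$ there is a height $L_F$, finite outside $F$, such that each set $\{L_F>R\}$ is an open neighbourhood of $F$.*
3. *Put $\rho(y,y')=\inf\{|v|:y'=\exp(v)y\}$. Then*
$$L_2(y,y')=\max\{\log^+(1/\rho(y,y')),\ 2BL_\infty(y)\}$$
*is a height on $X\times X$.*

*Proof.* We start with a general construction. Take a nontrivial irreducible representation with top exponent $\lambda_1$. Suppose it contains subsets $\mathcal V_y$ with $\mathcal V_{\gamma y}=\gamma\mathcal V_y$, each having at most one vector of norm $\le r_0$, up to sign. Then
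$$L(y)=\log^+\big(r_0/\inf\{|v|:v\in\mathcal V_y\}\big)$$
is a height. Property (H1) is clear. For (H2), suppose $\lambda_1\ell\le L(y)<\infty$, and let $v$ be the shortest vector of $\mathcal V_y$. For $h\in\Gamma_\ell$ we have $|hv|\le r_0$, so $hv$ is the shortest vector of $\mathcal V_{hy}$. Lemma 2.3 now gives (H2) with $b_0=\lambda_1/2$.

(1) If $X$ is compact, take $L_\infty=0$. Otherwise, by [GR], there is a $\Lambda$-invariant family of disjoint closed horoballs in $\mathbf H$ on whose complement $\Lambda$ acts cocompactly.

Let $v_0$ span $\bigwedge^{\dim U}\mathfrak u$. It generates an irreducible submodule of $\bigwedge^{\dim U}\mathfrak g$. Every horoball has the form $\{go:|g^{-1}v|\le1\}$ for some $v\in Gv_0$, unique up to sign. Let $\mathcal V$ be the set of vectors belonging to our family. Apply the construction to $\mathcal V_{g\Lambda}=g\mathcal V$, with $r_0=1$.

The resulting function $L_\infty(g\Lambda)$ is proportional to the depth of $g^{-1}o$ in the horoballs. So it is continuous, and each $y$ can be written as $g\Lambda$ with $|g|\le C(1+L_\infty(y))$. This gives properness. Conjugation by $g$ reduces the injectivity statement to the point $e\Lambda$.

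(2) Apply the construction to $\mathcal V_y=\{v\in V:y\in\exp(v)F\}$, with $r_0$ small.

(3) Both terms of the maximum satisfy (H1), with a common constant $b_1$. Let $b_0$ be small. Let $h\in\Gamma_\ell$, and suppose that $L=L_2(y,y')$ is finite and large in terms of $\ell$.

A term that is at most $L-(b_0+b_1)\ell$ is at most $L-b_0\ell$ after applying $h$. If the second term exceeds this bound, apply (H2) for $L_\infty$. If the first term exceeds it, let $v$ realise $\rho(y,y')$. For $L$ large,
$$|hv|\le e^{-L+(b_0+b_1+\lambda)\ell}\le c_0e^{-(L+b_1\ell)/2}\le c_0e^{-BL_\infty(hy)}.$$
By (1), $\rho(hy,hy')=|hv|$, and Lemma 2.3 applies. ∎

### 3.2 Long stays at large height are rare

Fix a height $L$. Put $\theta=b_0/(24b_1)$, and take $D$ from Lemma 2.1. Given $\ell$, $L_0$ and integers $n<N$, call $\gamma\in\Gamma$ *$(n,N)$-high for $y$* if there are a set $J\subset\{0,\dots,N\}$ containing $0$ and $N$, and elements $g_j\in\Gamma$ for $j\in J$, with $g_0=e$ and $g_N=\gamma$, such that:

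- (i) $|g_i^{-1}g_j|\le(j-i)\ell+2D$ for all $i<j$ in $J$;
- (ii) for $n\le j\le N$, at most $\theta j$ integers in $[0,j]$ lie outside $J$;
- (iii) $L(g_j^{-1}\gamma y)\ge L_0$ for all $j\in J$ with $j\le n$.

**Lemma 3.2.** *One can choose $\ell$ and $L_0$ so that the following holds. If $1/\theta\le n<N$ and $L(y)\le b_0\ell N/2$, then at most $C2^{-n}e^{\delta\ell N}$ elements are $(n,N)$-high for $y$.*

*Proof.* Choose $C_1\ge e^{2\delta D}$ with $\#\Gamma_{T+2D}\le C_1e^{\delta T}$ for all $T\ge0$. Choose $\varepsilon$ with $4C_1\varepsilon^\theta\le1/2$. Take $\ell\ge2D$ and $L_0$ so that (H2) holds for $\varepsilon$ and the radius $\ell+2D$.

Let $\gamma$ be high, and put $y_j=g_j^{-1}\gamma y$. Let $n'$ be the first $j\in J$ with $L(y_j)<L_0$, or $n'=N$ if there is none. Then $n'>n$.

Consecutive elements $i<j$ of $J\cap[0,n']$ define a *block* $g_i^{-1}g_j$ of length $j-i$, which maps $y_j$ to $y_i$. By (H1) it increases $L$ by at most $2b_1\ell(j-i)$. By (ii), the blocks of length at least two have total length at most $2\theta n'$.

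Consider the blocks of length one with $j<n'$. For these $L_0\le L(y_j)<\infty$. Say that such a block *fails* if $L(y_i)>L(y_j)-b_0\ell$.

We claim that more than $\theta n'$ blocks fail. Otherwise, apart from blocks of total length at most $3\theta n'+1\le4\theta n'$, every block has length one and decreases $L$ by at least $b_0\ell$. Then
$$L(y_0)\le L(y_{n'})-(1-4\theta)n'b_0\ell+8\theta n'b_1\ell\le L(y_{n'})-b_0\ell n'/2.$$
If $n'<N$, this gives $L(y_0)<L_0$. If $n'=N$, it gives $L(y_0)\le0$. Both contradict (iii), which proves the claim.

Now fix $n'$ and count. There are at most $C_1e^{\delta\ell(N-n')}$ choices for $g_{n'}^{-1}\gamma$. There are at most $4^{n'}$ choices for $J\cap[0,n']$ together with the positions of the failing blocks.

Choose the blocks in turn from $n'$ down to $0$, so that each acts on a point already determined. A block of length $i$ has at most $C_1e^{\delta\ell i}$ choices. By (H2), a failing block has at most $\varepsilon C_1e^{\delta\ell}$ choices. The total is at most $C_1(4C_1\varepsilon^\theta)^{n'}e^{\delta\ell N}$. Sum over $n'>n$. ∎

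Let $\mathcal G_n$ be the set of $\xi$ such that, for every $j\ge n$, at most $\theta j$ of the times $\ell,2\ell,\dots,j\ell$ are not $D$-thick. By Lemma 2.1, these sets increase to a $\nu$-conull set.

**Proposition 3.3.** *If $L$ is a height and $L(y)<\infty$, then*
$$\lim_{R\to\infty}\limsup_{T\to\infty}e^{-\delta T}\#\{\gamma\in\Gamma_T:L(\gamma y)>R\}=0.$$

*Proof.* Fix $n\ge1/\theta$ and $R\ge L_0+b_1(n\ell+D)$. For large $N$, consider the elements with $(N-1)\ell<|\gamma|\le N\ell$ and $L(\gamma y)>R$.

Suppose first that $O_{D_0}(\gamma)$ contains some $\xi\in\mathcal G_n$. Let $J$ consist of $0$, $N$, and those $0<j<N$ for which $j\ell$ is thick for $\xi$. For the latter put $g_j=f_{j\ell}(\xi)$. Then (i) holds because $D\ge2D_0$, (ii) holds because $\xi\in\mathcal G_n$, and (iii) follows from (H1). So there are at most $C2^{-n}e^{\delta\ell N}$ such elements.

The shadows of the remaining elements avoid $\mathcal G_n$ and have bounded overlap. By the shadow lemma, there are at most $C\nu(\mathcal G_n^c)e^{\delta\ell N}$ of them. Sum over $N$ and let $n\to\infty$. ∎

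### 3.3 The limiting measure

Put $\beta_T=e^{-\delta T}\sum_{\gamma\in\Gamma_T}\mathsf D_{\gamma x}$, and let $\mathcal M$ be the set of its limit points as $T\to\infty$. Apply Proposition 3.3 to $L_\infty$ and to each $L_F$. This shows that no mass escapes, that $\mathcal M$ is tight and compact, and that every $\beta\in\mathcal M$ vanishes on finite orbits.

Let $\eta$ be a vague limit point of the $\eta_T$. We must prove that $\eta=m\otimes m_X$. By (1.1) and tightness, $\eta$ lives on $\partial\mathbf H\times\mathbb R\times X$ and projects to $m$.

The measure $\eta$ is $\Gamma$-invariant. To see this, consider the action
$$g(z,s,y)=\big(gz,\ s+d(o,gz)-d(o,z),\ gy\big),\qquad g\in\Gamma,\ z\in\mathbf H.$$
It extends continuously to the boundary, where it is the action on horospheres. It changes $\eta_T$ only by replacing $u(\gamma^{-1}o)$ with $u(\gamma^{-1}go)$, and the difference tends to $0$ as $|\gamma|\to\infty$.

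We lift $\eta$ to a right $M$-invariant measure on $\Omega\times X$. Comparing $\eta_T$ with $\beta_{T-t+1+d(o,q)}$ shows that for every $t$ there is $\beta^{(t)}\in\mathcal M$ with
$$\text{the $X$-marginal of }\eta|_{\{s\le-t\}}\ \le\ Ce^{-\delta t}\beta^{(t)}.\tag{3.1}$$

**Lemma 3.4.** *We have $\sup_{\beta\in\mathcal M}(\beta\otimes\beta)\{L_2\ge R\}\to0$ as $R\to\infty$.*

*Proof.* Each $\beta\in\mathcal M$ is a multiple of the $X$-marginal of $\eta'|_{\{s\le0\}}$, for a limit point $\eta'$ formed with $q=o$ and $u$ constant. Apply Lemma 2.2 to the restriction of $\eta'$ to $\Omega\times\Gamma z$. It shows that an atom $z$ of $\beta$ has a finite orbit. Hence $\beta$ has no atoms.

The sets $\{L_2\ge R\}$ are closed and decrease to the diagonal. The lemma follows from the compactness of $\mathcal M$. ∎

### 3.4 Positive dimension in the fibres

For $k\in K$, $t\ge0$ and $y,y'\in X$, define
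$$d_{k,t}(y,y')=\inf\{e^{\lambda t}|a_{-t}k^{-1}w|:w\in V,\ y'=\exp(w)y\}.$$
This depends on $k$ only through $\xi=k\xi_0$. The exponents of $a_t$ lie in $[-\lambda,\lambda]$. So $d_{k,t}$ is nondecreasing in $t$, and
$$d_{k,0}=\rho,\qquad d_{k,t+1}\le e^{2\lambda}d_{k,t}.\tag{3.2}$$

Fix $R>0$. Disintegrate $\eta|_{W_R}=\int\eta_k\,d\nu(k)$, where $\eta_k$ is a measure on $[-R,R]\times X$ whose total mass does not depend on $k$. Let $\psi_\xi$ be the $X$-marginal of $\eta_k$.

**Proposition 3.5.** *There are $c,r_1>0$ such that, for $\nu$-almost every $k$ and all sufficiently large integers $t$,*
$$(\psi_\xi\otimes\psi_\xi)\{d_{k,t}<r_1\}\le e^{-ct}.$$

*Proof.* Take $\theta,D,\ell,L_0$ from §3.2 for the height $L_2$. Choose $r_1\le e^{-L_0-\lambda D}$ so small that $\exp$ is a local diffeomorphism on the ball of radius $r_1$. Then the sets $\{d_{k,t}<r_1\}$ are open.

If $N\ell$ is thick for $\xi$, let $\psi_\xi^N$ be the $\nu$-average of $\psi_{\xi'}$ over $\xi'\in O_D(f_{N\ell}(\xi))$. For almost every $\xi$,
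$$\psi_\xi^N\to\psi_\xi\quad\text{weakly as }N\to\infty\text{ through thick times}.\tag{3.3}$$
This is Lebesgue differentiation along shadows. Indeed, if $O_D(f)$ meets $O_D(f')$ and $|f'|\ge|f|$, then $O_D(f')\subset O_{6D}(f)$. So the shadow lemma and Vitali's covering argument give the required maximal inequality.

Fix $n_0\ge1/\theta$. Let $t$ satisfy $n:=\lfloor t/\ell\rfloor\ge n_0$. For $N>n$ put
$$I_N=\int_{\{\xi\in\mathcal G_{n_0}:\ N\ell\text{ thick}\}}(\psi_\xi\otimes\psi_\xi^N)\{d_{k,t}<r_1\}\,d\nu(\xi).$$
Take $\xi$ in this domain, and suppose $d_{k,t}(y,y')<r_1$. For every thick time $j\ell\le t$, (2.2) gives $\rho(f_{j\ell}^{-1}y,f_{j\ell}^{-1}y')\le e^{-L_0}$. Therefore $f=f_{N\ell}(\xi)$ is $(n,N)$-high for the pair $(f^{-1}y,f^{-1}y')$.

Put $\Psi_f=\int_{O_D(f)}\psi_\xi\,d\nu$. By (2.1), the element $f^{-1}$ moves the points of $W_R$ with direction in $O_D(f)$ to levels at most $R+3D-N\ell$. By invariance and (3.1),
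$$f^{-1}_*\Psi_f\le Ce^{-\delta N\ell}\beta,$$
where $\beta\in\mathcal M$ depends on $N$ but not on $f$. Also $\nu(O_D(f))^{-1}\le Ce^{\delta N\ell}$. Summing over $f$ and applying Lemma 3.2, we get
$$\begin{aligned}I_N&\le Ce^{-\delta N\ell}\int\#\{f\in\Gamma_{N\ell+D}:f\text{ is }(n,N)\text{-high for }z\}\,d(\beta\otimes\beta)(z)\\&\le C2^{-n}+C(\beta\otimes\beta)\{L_2>b_0\ell N/2\}.\end{aligned}$$
The last term tends to $0$ as $N\to\infty$, by Lemma 3.4.

For $\xi\in\mathcal G_{n_0}$, the thick times have lower density at least $1/2$. By (3.3), openness and Fatou's lemma,
$$\int_{\mathcal G_{n_0}}(\psi_\xi\otimes\psi_\xi)\{d_{k,t}<r_1\}\,d\nu\le2\liminf_{N\to\infty}\frac1N\sum_{n<N'\le N}I_{N'}\le C2^{-t/\ell}.$$
Apply the Borel–Cantelli lemma with $c=(\log2)/(2\ell)$, and let $n_0\to\infty$. ∎

## 4 The unipotent invariance of the limiting measure

In this section $y=(\omega,z)$ denotes a point of $\Omega\times X$. For $w\in V^+$ define
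$$\tau_w(gU,z)=(gU,\exp(gw)z).$$
This is well defined because $U$ fixes $w$. It is an action of the vector group $V^+$, since in case (a) the space $V^+$ is an abelian subalgebra of $\mathfrak u$. It commutes with $\Gamma$.

### 4.1 Ergodic components

We need an ergodic decomposition that is equivariant under $\tau$ at every point where it is defined.

The action of $\Gamma$ on $\Omega$ is free outside countably many directions, hence $m$-almost everywhere. It is topologically amenable, because $U$ is amenable [AR]. By [CFW], there is an invariant conull Borel set $\Omega_0$ on which the action is free and the orbit relation is an increasing union of finite Borel equivalence relations $\sim_n$.

Fix a continuous function $\chi>0$ on $\Omega$ with $\int\chi\,dm=1$. For $y=(\omega,z)$ with $\omega\in\Omega_0$, put
$$\sigma_y^n=\frac{\sum_{\gamma:\,\gamma\omega\sim_n\omega}\chi(\gamma\omega)\,\mathsf D_{\gamma y}}{\sum_{\gamma:\,\gamma\omega\sim_n\omega}\chi(\gamma\omega)}.$$
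These are the conditional measures of the probability measure $\chi\eta$ for a decreasing sequence of $\sigma$-algebras, whose intersection consists of the $\Gamma$-invariant sets.

Let $Y_0$ be the set of $y$ for which $\sigma_y^n$ converges weakly to a probability measure $\sigma_y$. By the reverse martingale theorem, $Y_0$ is conull and
$$\chi\eta=\int\sigma_y\,d(\chi\eta)(y).$$
Moreover, for almost every $y$, we have $\sigma_{y'}=\sigma_y$ for $\sigma_y$-almost every $y'$.

The formula for $\sigma^n_y$ shows that $Y_0$ is invariant under $\Gamma$ and $\tau$, and that for **every** $y\in Y_0$,
$$\sigma_{\gamma y}=\sigma_y,\qquad\sigma_{\tau_wy}=(\tau_w)_*\sigma_y.\tag{4.1}$$
We fix a metric inducing the weak topology on probability measures.

### 4.2 The drift

Let $S(y)=\{w\in V^+:(\tau_w)_*\sigma_y=\sigma_y\}$. This is a closed subgroup of $V^+$.

**Proposition 4.1.** *For $\eta$-almost every $y$, the group $S(y)$ contains a line.*

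*Proof.* Suppose not. Then there are $r_2,R>0$ such that the $\Gamma$-invariant Borel set
$$Y_1=\{y\in Y_0:S(y)\text{ contains no }w\text{ with }0<|w|\le r_2\}$$
satisfies $\mu_0:=\eta(Y_1\cap W_R)>0$.

**Step 1: choice of constants.** Take $c,r_1$ from Proposition 3.5. Cover the unit ball of $V$ by $C_0$ sets of diameter at most $e^{-2\lambda}/2$. Choose $\theta>0$ so small that, for large $N$,
$$C_0^{\theta N}\sum_{j\le\theta N}\binom Nj\le e^{cN/2}.\tag{4.2}$$
Take $D$ from Lemma 2.1 for $\theta/8$; we use it with $\ell=1$. By Lemma 2.3 there is $c_1\in(0,1)$ such that, for all large $t$ and every $v\in V$,
$$|hv|\ge c_1e^{\lambda t}|v|\quad\text{for at least }7/8\text{ of the }h\in\Gamma_t.\tag{4.3}$$

For a unit vector $w_0\in V^+$ we have $|gw_0|=e^{\lambda s(gU)}$. Put $R'=R+D+\lambda^{-1}\log(1/c_1)$. If $y\in W_R\cap\Theta_t$, then (2.2) and (4.3) give $hf_t^{-1}y\in W_{R'}$ for at least $7/8$ of the $h\in\Gamma_t$.

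By Lusin's theorem, choose a compact set $\mathcal K\subset Y_1\cap W_{R'}$ on which $y\mapsto\sigma_y$ is continuous. We require that $Z=(Y_1\cap W_{R'})\setminus\mathcal K$ has measure at most $\varepsilon$, where $\varepsilon$ is fixed in Step 2.

**Step 2: most times are good.** Call an integer $t$ *good* for $y\in Y_1\cap W_R$ if $y\in\Theta_t$ and $hf_t^{-1}y\in\mathcal K$ for at least $3/4$ of the $h\in\Gamma_t$.

If $t$ is large and thick but not good, then $hf_t^{-1}y\in Z$ for more than $1/8$ of the $h$. By (2.3) and invariance,
$$\int_{W_R\cap\Theta_t}\#\{h\in\Gamma_t:hf_t^{-1}y\in Z\}\,d\eta\le\#\Gamma_{t+D}\int_Z\#\{h\in\Gamma_t:s(h^{-1}y)\le R+D-t\}\,d\eta(y).$$
Let $\xi$ be the direction of $y\in Z$. By (2.1), the two conditions on $h$ in the last integrand confine $ho$ to a ball of bounded radius about $\xi(t)$. So that integrand is bounded.

By Markov's inequality, the set of $y\in Y_1\cap W_R$ for which $t$ is thick but not good has measure at most $C_2\varepsilon$. The constant $C_2$ depends on neither $t$ nor $\varepsilon$. Fix $\varepsilon\le\mu_0/4$ with $C_2\varepsilon\le\theta\mu_0/8$.

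Together with Lemma 2.1, this shows that for large $N$ the proportion of non-good times in $\{1,\dots,N\}$ has integral at most $\theta\mu_0/2$ over $Y_1\cap W_R$. Therefore
$$E_N=\{y\in\mathcal K\cap W_R:\text{at most }\theta N\text{ of the times }1,\dots,N\text{ are not good}\}$$
has measure at least $\mu_0/4$.

**Step 3: two points that separate at a good time.** Fix a small $r<r_1$ with $e^{\lambda(R'+D)}r\le r_2$. We claim that for every $i\in\mathbb N$ there are $t\ge i$ and points $y=(k,s,z)$, $y'=(k,s',z')$ of $Y_1\cap W_R$ such that $t$ is good for both, and
$$|s-s'|\le\tfrac1i,\qquad\operatorname{dist}(\sigma_y,\sigma_{y'})\le\tfrac1i,\qquad e^{-2\lambda}r<d_{k,t}(z,z')\le r.\tag{4.4}$$

Suppose this fails for some $i$. By Step 2 and Proposition 3.5, there is $\mu_1>0$ with the following property. For every large $N$, some $k$ satisfies
$$\eta_k(E_{N,k})\ge\mu_1,\qquad(\psi_\xi\otimes\psi_\xi)\{d_{k,N}<r_1\}\le e^{-cN},\tag{4.5}$$
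where $E_{N,k}$ is the fibre of $E_N$ over $k$. Call a subset of this fibre *$t$-small* if $d_{k,t}\le r$ on all pairs of its $X$-coordinates.

Since $\mathcal K$ is compact, we can cut $E_{N,k}$ into $i$-small pieces on which $s$ and $\sigma_y$ vary by at most $1/i$. The number of pieces is bounded independently of $N$ and $k$. Cut each piece further according to its set of non-good times in $\{1,\dots,N\}$. Now pass from $t$-small pieces to $(t+1)$-small pieces, for $t=i,\dots,N-1$.

- If $t$ is good for a piece, the failure of (4.4) gives $d_{k,t}\le e^{-2\lambda}r$ on it. By (3.2), the piece is already $(t+1)$-small.
- If $t$ is not good, we cut the piece into at most $C_0$ parts. Fix one of its $X$-coordinates $z_0$, and write the others as $\exp(ka_tv)z_0$ with $|v|\le re^{-\lambda t}$. Cut this ball of vectors into $C_0$ sets of diameter at most $re^{-\lambda t}e^{-2\lambda}/2$. Since $r$ is small, $\exp(v')\exp(-v)=\exp(v'')$ with $|v''|\le2|v'-v|$. So $d_{k,t}\le e^{-2\lambda}r$ on each part, and each part is $(t+1)$-small.

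By (4.2), we end with $Q\le Ce^{cN/2}$ pieces, all $N$-small. The condition $d_{k,N}\le r$ is closed, so it holds on the closures of their projections to $X$. These closures cover a set of $\psi_\xi$-measure at least $\mu_1$. By Cauchy–Schwarz and (4.5), $\mu_1^2/Q\le e^{-cN}$. This is false for large $N$, and the claim follows.

**Step 4: passage to the limit.** For large $i$, take $t,y,y'$ as in (4.4). Write $z'=\exp(w)z$, where $w$ realises $d_{k,t}(z,z')$, and put $v=f_t^{-1}w$. By (2.2),
$$e^{-\lambda(D+2)}r\le e^{\lambda t}|v|\le e^{\lambda D}r.$$
Since $\frac14+\frac14+\frac18<1$, there is $h\in\Gamma_t$ which satisfies (4.3) for $v$, and for which $\gamma_i=hf_t^{-1}$ maps both $y$ and $y'$ into $\mathcal K$. Put $w_i=hv$. Then
$$\gamma_iz'=\exp(w_i)\gamma_iz,\qquad c_1e^{-\lambda(D+2)}r\le|w_i|\le e^{\lambda D}r.$$

Write $h=k_ia_{|h|}k_i'$. Let $\lambda'\in[0,\lambda)$ bound the exponents of $a_t$ other than $\lambda$. Every $v'\in V$ satisfies
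$$\operatorname{dist}(hv',k_iV^+)\le e^{\lambda't}|v'|.$$
Apply this to $v$, and to the vectors $f_t^{-1}ka_sw_0$ with $w_0\in V^+$ of norm one. All of these have norm $O(e^{-\lambda t})$. Hence $w_i$ and the vectors $\gamma_ika_sw_0$ lie within $o(1)$ of $k_iV^+$.

Pass to a subsequence along which $k_i\to k_\infty$, $w_i\to w_\infty$ and $\gamma_iy\to y_\infty=(g_\infty U,z_\infty)\in\mathcal K$. Then $g_\infty V^+\subset k_\infty V^+$, so these spaces are equal, and they contain $w_\infty$. Thus $w_\infty=g_\infty w^*$ with $w^*\in V^+$ and
$$0<|w^*|\le e^{\lambda(R'+D)}r\le r_2.$$
The $\Omega$-coordinates of $\gamma_iy$ and $\gamma_iy'$ differ by right multiplication by $a_{s'-s}$, which tends to the identity. So $\gamma_iy'\to\tau_{w^*}y_\infty$, and this point lies in $\mathcal K$.

By (4.1), (4.4) and continuity on $\mathcal K$,
$$\sigma_{y_\infty}=\sigma_{\tau_{w^*}y_\infty}=(\tau_{w^*})_*\sigma_{y_\infty}.$$
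This contradicts $y_\infty\in Y_1$. ∎

## 5 Proof of Theorem 1.4: the limiting measure is Haar in the fibres

Let $\mathfrak s(y)\ne0$ be the identity component of $S(y)$. It depends only on $\sigma_y$. Disintegrate $\sigma_y$ over $\Omega$. Each $\tau_w$ preserves the fibres, so for almost every $gU$ the conditional measure on $X$ is invariant under $\exp(g\,\mathfrak s(y))$.

It suffices to show that almost all these conditional measures equal $m_X$. Integrating over $y$ then gives $\chi\eta=\chi m\otimes m_X$.

### 5.1 Tori

For $y=(gU,z)$, let $E(y)$ be the smallest rational subspace of $V$ containing $g\,\mathfrak s(y)$. Then $E(\gamma y)=\gamma E(y)$.

Apply Lemma 2.2 to the image of $\eta$ under $y\mapsto(gU,E(y))$. It shows that, almost surely, $E(y)$ has a finite orbit. By Zariski density and irreducibility, $E(y)=V$. So $g\,\mathfrak s(y)$ has dense image in the torus, and the conditional measures equal $m_X$.

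### 5.2 Lattice quotients

For a closed connected subgroup $H<G$, let $p_H$ span $\bigwedge^{\dim H}\mathfrak h$. We use the following form of Ratner's theorem. See [Ra], [MS, Theorem 2.2] and [DM, Theorems 2.1 and 3.4].

**Theorem 5.1.** *There is a countable family $\mathcal H$ of proper nontrivial closed connected subgroups of $G$ with the following properties.*

1. *For $H\in\mathcal H$, the orbit $\Lambda p_H$ is closed and discrete.*
2. *Let $\mu$ be a probability measure on $G/\Lambda$ that is invariant under a nontrivial one-parameter unipotent subgroup $U_1$. If $\mu\{g\Lambda:U_1\subset gHg^{-1}\}=0$ for every $H\in\mathcal H$, then $\mu=m_X$.*

Fix $H\in\mathcal H$, and put $\mathcal V_{g\Lambda}=g\Lambda p_H$. For $R_1>0$ define
$$Z=\{(k,s,z):\text{some }v\in\mathcal V_z\text{ satisfies }|a_{-t}k^{-1}v|\le R_1\text{ for all }t\ge0\}.$$

**Lemma 5.2.** *We have $\eta(Z)=0$.*

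*Proof.* Let $(k,s,z)\in Z\cap\Theta_t$, with corresponding vector $v$. By (2.2), the vector $v'=f_t^{-1}v\in\mathcal V_{f_t^{-1}z}$ satisfies $|v'|\le R_2$ and $|f_tv'|\le R_1$, where $R_2$ does not depend on $t$. By (2.3) and (3.1), there is $\beta\in\mathcal M$ with
$$\eta(Z\cap W_R\cap\Theta_t)\le Ce^{-\delta t}\int\#\{f\in\Gamma_{t+D}:|fv'|\le R_1\text{ for some }v'\in\mathcal V_z\text{ with }|v'|\le R_2\}\,d\beta(z).$$

Given $\varepsilon>0$, choose a compact subset of $X$ whose complement has measure at most $\varepsilon$ for every member of $\mathcal M$. For $z$ in this subset, Theorem 5.1(1) shows that the relevant vectors $v'$ are bounded in number and lie in a fixed compact subset of $Gp_H$.

No vector of $Gp_H$ is $G$-fixed, because $\mathfrak h$ is not an ideal. So each $v'$ has a component of norm bounded below in some nontrivial irreducible summand of $\bigwedge^{\dim H}\mathfrak g$. By Lemma 2.3, for large $t$ the integrand is at most $\varepsilon e^{\delta t}$ on the compact subset.

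Hence $\eta(Z\cap W_R\cap\Theta_t)\le C\varepsilon$ for large $t$, with $C$ independent of $\varepsilon$. Now use (2.4). ∎

Consider a conditional measure over $(k,s)$. It is invariant under $U_1=\exp(\mathbb R\,kw)$ for some $0\ne w\in V^+$.

Suppose that $U_1\subset gHg^{-1}$. Being unipotent, $U_1$ fixes $gp_H$, so $w$ annihilates $k^{-1}gp_H$. The root vector $w$ belongs to an $\mathfrak{sl}_2$-triple whose semisimple element is a positive multiple of the generator of $A$. Therefore $k^{-1}gp_H$ has only nonnegative weights, and
$$|a_{-t}k^{-1}gp_H|\le|gp_H|\qquad(t\ge0).$$
Thus $(k,s,g\Lambda)$ lies in the set $Z$ for this $H$ and some integer $R_1$.

By Lemma 5.2, almost every conditional measure vanishes on all of these countably many sets. By Theorem 5.1(2), it equals $m_X$. This proves Theorem 1.4. ∎

## 6 Proof of Theorem 1.1 and of the corollaries

### 6.1 Proof of Theorem 1.1

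We may take $o=p$. Suppose first that $\Gamma x$ is infinite. The set $\{s=0\}$ is $m$-null, and $\eta_T\{s\le-R\}\le Ce^{-\delta R}$. So we may restrict the convergence in Theorem 1.4 to $\{s\le0\}$. This gives
$$e^{-\delta T}\sum_{d(o,\gamma q)\le T}u(\gamma^{-1}o)\,\mathsf D_{\gamma q}\otimes\mathsf D_{\gamma x}\longrightarrow\kappa\,\nu_q(u)\,\nu_o\otimes m_X.$$
By linearity this holds for every $u\in C(\overline{\mathbf H})$, which proves the theorem in this case.

Now suppose that $\Gamma x$ is finite. The stabiliser $\Gamma'$ of $x$ has finite BMS measure and the same Patterson–Sullivan density as $\Gamma$. Apply (1.1) to $\Gamma'$ with base points $\gamma_0^{-1}p$ and $q$. It shows that every coset $\gamma_0\Gamma'$ contributes the same multiple of $\nu_p\otimes\nu_q$. ∎

### 6.2 The limiting measure on $\Gamma\backslash G$

*Proof of Corollary 1.2.* Write $\varphi(\Gamma g)=\sum_{\gamma\in\Gamma}F(\gamma g)$ with $F\in C_c(G)$. By linearity and a partition of unity, it suffices to treat $F\ge0$ supported in $\{g:d(go,p)\le\varepsilon\}$, up to a factor that tends to $1$ as $\varepsilon\to0$.

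If $g=\gamma g_0\alpha$, then $|\alpha|=d(go,\gamma g_0o)$. Put $\overline F(g\Lambda)=\sum_{\alpha\in\Lambda}F(g\alpha)$. The sum in the corollary lies between $\Sigma(T-\varepsilon)$ and $\Sigma(T+\varepsilon)$, where
$$\Sigma(T)=\sum_{d(p,\gamma g_0o)\le T}\overline F(\gamma g_0\Lambda).$$
The point $g_0\Lambda$ has an infinite $\Gamma$-orbit, so Theorem 1.1 gives
$$e^{-\delta T}\Sigma(T)\longrightarrow\frac{\kappa\,\|\nu_p\|\,\|\nu_{g_0o}\|}{\operatorname{vol}(G/\Lambda)}\int_GF\,dg.$$
On the support of $F$, the ratio $\|\nu_{go}\|/\|\nu_p\|$ lies in $[e^{-\delta\varepsilon},e^{\delta\varepsilon}]$. Let $\varepsilon\to0$. ∎

### 6.3 Other norms and Apollonian packings

Let $\Phi\in C(\overline{\mathbf H}\times\overline{\mathbf H})$, and suppose that
$$b(\gamma)=|\gamma|+\Phi(\gamma o,\gamma^{-1}o)+o(1)\qquad(|\gamma|\to\infty).$$
Apply Theorem 1.1 on a partition into sets with null boundary on which $\Phi$ is nearly constant. We obtain
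$$e^{-\delta T}\sum_{b(\gamma)\le T}\mathsf D_{\gamma o}\otimes\mathsf D_{\gamma^{-1}o}\otimes\mathsf D_{\gamma x}\longrightarrow\kappa\,e^{-\delta\Phi}(\nu\otimes\nu)\otimes m_x.\tag{6.1}$$
For $G=\mathrm{SO}(d,1)^\circ$ with curvature $-1$, the Cartan decomposition shows that $b=\log\|\cdot\|$ has this form for every norm on matrices. So the orbits equidistribute along the balls of any norm.

*Proof of Corollary 1.3.* We recall some standard facts [GLMWY; KO, §2]. The Apollonian group $\mathcal A<\mathrm{GL}_4(\mathbb Z)$ is generated by reflections $S_1,\dots,S_4$ that preserve the Descartes form, of signature $(3,1)$. Its subgroup $\Gamma$ of even words is geometrically finite and Zariski dense in $G\cong\mathrm{SO}(3,1)^\circ$.

Let $v_0$ be the root quadruple of the packing. Apart from the four initial circles, the circles correspond bijectively to the nontrivial $\gamma\in\mathcal A$. The curvature of the circle is the largest entry of $\gamma v_0$, which equals $\|\gamma v_0\|_\infty$.

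It therefore suffices to treat $\gamma v$, with $\gamma\in\Gamma$, for $v=v_0$ and for $v=S_1v_0$. By hypothesis $v\notin\mathbb Q^4$. The fixed points in $\mathbb R^4/\mathbb Z^4$ of a finite index subgroup of $\Gamma$ form a closed subgroup with trivial Lie algebra, so they are rational. Hence $x=v\bmod\mathbb Z^4$ has an infinite orbit.

The group $\mathcal A$ acts by left multiplication on the invertible matrix of augmented curvature–centre coordinates of a Descartes configuration [GLMWY]. In a bounded packing, each row of this matrix is bounded by a constant times the absolute value of its curvature. Thus $\|\gamma v\|_\infty\asymp e^{|\gamma|}$.

Let $\xi$ and $\zeta$ be the directions of $\gamma o$ and $\gamma^{-1}o$. Let $n_\xi$ be the unit null vector representing $\xi$, in the same half of the cone as $v$. With $F$ as in the proof of Lemma 2.3, the Cartan decomposition gives
$$\gamma v=e^{|\gamma|}\big(F(\zeta,v)\,n_\xi+o(1)\big).$$
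So $F(\cdot,v)$ is positive on the limit set, and (6.1) applies to $b(\gamma)=\log\|\gamma v\|_\infty$.

Outside finitely many hyperplane sections of $\partial\mathbf H$, the position of the largest entry of $n_\xi$ is locally constant. These sections are $\nu$-null by Lemma 2.3(1), since $V'_\xi$ is the orthogonal complement of $n_\xi$ for the Descartes form. Away from them, the curvature modulo one is, for large $|\gamma|$, a locally fixed coordinate of $\gamma x$. By (6.1), each coordinate of $\gamma x$ is asymptotically uniform and independent of $\xi$. ∎

## Appendix A: Counting in cosets of a subgroup of infinite index

**Lemma A.1.** *If $\Delta<\Gamma$ has infinite index, then $\max_{g\in\Gamma}\#(\Delta g\cap\Gamma_T)=o(e^{\delta T})$.*

*Proof.* We first show that $\#(\Delta\cap\Gamma_T)=o(e^{\delta T})$. If $\sum_{\gamma\in\Delta}e^{-\delta|\gamma|}<\infty$, this follows by dominated convergence.

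Otherwise $\Delta$ is divergent, with critical exponent $\delta$. By [DOP, Proposition 2] it has the same limit set as $\Gamma$, so it is non-elementary. Its conformal density of dimension $\delta$ is unique up to scale [Ro], so it is $(\nu_p)$. The BMS measure of $\Delta$ is therefore the lift of that of $\Gamma$ to a cover of infinite degree, and it is infinite. In this case [Ro, Theorem 4.1.1] gives the bound $o(e^{\delta T})$.

Now let $Q=\Delta g\cap\Gamma_T$ and $\varepsilon>0$. By (1.1) and the absence of atoms, there is $R$ such that, for large $T$, all but $\varepsilon e^{2\delta T}$ pairs $(f,f')\in\Gamma_T^2$ satisfy
$$|f'f^{-1}|=d(f^{-1}o,f'^{-1}o)\ge2T-R.$$
For such a pair, $f'o$ is within distance $T$ of both $o$ and $f'f^{-1}o$. So it lies within bounded distance of their midpoint. Hence the product $f'f^{-1}$ determines the pair up to at most $C_R$ choices.

For $f,f'\in Q$, this product belongs to $\Delta\cap\Gamma_{2T}$. Therefore
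$$(\#Q)^2\le\varepsilon e^{2\delta T}+C_R\,\#(\Delta\cap\Gamma_{2T}),$$
uniformly in $g$. The lemma follows. ∎
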